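\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\Gm{\mathbb G_m}
\newcommand\C{\mathcal C}
\newcommand\A{\mathcal A}
\newcommand\D{\mathcal D}
\newcommand\R{\mathcal R}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[An almost linear bound for $\gcd(u-1,v-1)$]
{An almost linear bound for $\gcd(u-1,v-1)$\\ on algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
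Corvaja and Zannier proved that multiplicatively independent $S$-units $u,v$
of degree at most $H$ on a complex curve of genus $g$ satisfy
$\deg\gcd(u-1,v-1)\ll H^{2/3}\chi^{1/3}$, where $\chi=2g-2+\#S$. We show that
$2/3$ can be lowered to any positive number. More precisely, the degree of the
gcd is $O(\chi\log^{16}(3+H/\chi))$ with an absolute constant. We also show
that on a curve of degree $d$ and genus $g$ in a torus, defined over a fixed
number field and not a coset, the number and the orders of the torsion points
are $O((d+g)\log^{17}3d)$. Both estimates are sharp up to the logarithms.
\end{abstract}

\maketitle

\section{Introduction}

Bugeaud, Corvaja and Zannier \cite{BCZ} showed that
$\log\gcd(a^n-1,b^n-1)=o(n)$ for multiplicatively independent integers $a,b$.
For complex polynomials the degree of this gcd is bounded in $n$, by Ailon and
Rudnick \cite{AR}; see also \cite{Os}. Geometric applications need more,
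namely an estimate which is uniform in the underlying curve and in the set of
zeros and poles. To state the known one we fix some notation.

\medskip\noindent
{\bf Definition.} Let $\C$ be a compact connected Riemann surface of genus
$g$, let $S\subset\C$ be finite, and put $\chi=2g-2+\#S$. An {\em $S$-unit} is
a meromorphic function without zeros and poles outside $S$. Two $S$-units
$u,v$ are {\em independent} if $u^av^b$ is nonconstant for all
$(a,b)\in\ZZ^2\setminus\{0\}$. We write $H=\max(\deg u,\deg v)$ and
\[
\deg\gcd(u-1,v-1)=\sum_{\xi\notin S}\min\{\ord_\xi(u-1),\ord_\xi(v-1)\}.
\]

\begin{theorem}[Corollary 2.3 of \cite{CZ1}]\label{th:CZ}
Independent $S$-units satisfy
\[
\deg\gcd(u-1,v-1)\le 3\sqrt[3]{2}\,H^{2/3}\chi^{1/3}.
\]
\end{theorem}

This inequality is proved with a Wronskian. It is the key to the function
field case of Vojta's conjecture for the complement of a conic and two lines
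\cite{CZ1}. It has analogues, with a bound of the shape $\varepsilon H$, in
several variables \cite{GSW} and on abelian varieties \cite{Ga}. The closest
recent work is that of Dolce and Zucconi \cite{DZ} on the multiplicity of a
point on a curve of degree $H$ and genus $g\ge2$ in an abelian variety. They
obtain the bound $O(H^{2/3}g^{1/3})$, again with a Wronskian. Using the
counting theorem of \cite{BNZ} they also obtain a power of $\log H$, but the
constant and the exponent then depend on $g$ in an unspecified way.

Passing to an unramified cover of $\C\setminus S$ multiplies the degree of the
gcd, $H$ and $\chi$ by the same number. The natural question is therefore the
following one, for which no exponent below $2/3$ seems to have been known.

\begin{problem}\label{pb:1}
For which $\theta\le1$ is there a constant $C_\theta$ such that
$\deg\gcd(u-1,v-1)\le C_\theta H^\theta\chi^{1-\theta}$ for all $\C$, $S$ and
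all independent $S$-units $u,v$?
\end{problem}

There is an arithmetic counterpart. A curve of degree $d$ in $\Gm^2$ which is
not a translate of a subtorus has at most $11d^2$ torsion points \cite{BS}. If
it has geometric genus $g$ and is defined over a fixed number field, then
their orders are $O((d\sqrt{d+g})^{1+\varepsilon})$ by \cite{CZ2}.

\begin{problem}\label{pb:2}
How large can the number and the orders of these torsion points be in terms of
$d$ and $g$?
\end{problem}

We answer Problem~\ref{pb:1} for all $\theta\ne0$, and Problem~\ref{pb:2} up
to logarithmic factors. Both answers come from one counting theorem. Here and
below $C$ denotes an absolute constant, not always the same.

\begin{theorem}\label{th:main}
Let $u,v$ be independent $S$-units and let $T\ge\max(3,H/\chi)$. The number of
points of $\C\setminus S$ at which $(u,v)$ is a torsion point of $\Gm^2$ of
order at most $T$ does not exceed $C\chi(\log T)^{16}$.
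\end{theorem}

\begin{corollary}\label{co:gcd}
Independent $S$-units satisfy
\[
\deg\gcd(u-1,v-1)\le C\chi\log^{16}(3+H/\chi).
\]
In particular every $\theta\in(0,1]$ is admissible in Problem~\ref{pb:1}.
\end{corollary}

Thus the degree of the gcd is at most
$\varepsilon H+C\chi\log^{16}(1/\varepsilon)$ for $0<\varepsilon\le1/2$, while
Theorem~\ref{th:CZ} gives $\varepsilon H+C\chi\varepsilon^{-2}$. The next
statement sharpens \cite[Theorem 1.2]{CZ1}, where the bound is $\varepsilon H$
for large $H/\chi$.

\begin{corollary}\label{co:abc}
For every $A\in\CC[U,V]$ without repeated factors there is a constant $C_A$
such that all independent $S$-units with $A(u,v)\not\equiv0$ satisfy
\[
\sum_{\xi\notin S}\max\{0,\ord_\xi A(u,v)-1\}\le C_A\,\chi\log^{16}(3+H/\chi).
\]
\end{corollary}

\begin{corollary}\label{co:tors}
Let $\Gamma\subset\Gm^n\subset\mathbb P^n$ be an absolutely irreducible curve
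of degree $d$ and geometric genus $g$, defined over a number field of degree
$\kappa$, which is not a translate of a subtorus. Then $\Gamma$ contains
$O_n((d+g)\log^{16}(3\kappa d))$ torsion points, and each of them has order
$O_n(\kappa(d+g)\log^{17}(3\kappa d))$.
\end{corollary}

For rational curves the previous bounds were $d^2$ for the number and
$d^{3/2+\varepsilon}$ for the order. Elementary examples show that, as far as
$\chi$, $d$ and $g$ are concerned, only the logarithms can still be improved.

\begin{proposition}\label{pr:ex}
{\rm(i)} There are independent $S$-units with $\deg\gcd(u-1,v-1)\ge\chi/2$ and
with $\chi$ and $H/\chi$ arbitrarily large. In particular no $\theta<0$ is
admissible in Problem~\ref{pb:1}.

{\rm(ii)} For $d\ge2$ and $0\le g\le d^2$ there is a curve in $\Gm^2$ as in
Corollary~\ref{co:tors}, defined over $\QQ$, of degree at most $d$ and genus at
most $g$, which has a torsion point of order $m\ge(d+g)/6$ and at least $m-1$
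torsion points.
\end{proposition}

\begin{remark}
By the Lefschetz principle, Theorem~\ref{th:main} and
Corollaries~\ref{co:gcd} and \ref{co:abc} hold over every algebraically closed
field of characteristic zero. In positive characteristic the degree of the gcd
can be proportional to $H$ for fixed $S$, see \cite{Si}.
\end{remark}

The proof begins as in Pila and Zannier \cite{PZ}: torsion points become
rational points on the transcendental curve
$\frac1{2\pi i}(\log u,\log v)$. We cover them by about $\chi$ discs. By the
determinant method of Bombieri and Pila \cite{BP}, used with a logarithmic
degree as in \cite{Ma}, the points in one disc lie on an algebraic curve of
small degree. The difficulty is to bound the number of intersections with
these auxiliary curves, since one disc may contain very many of them. We
therefore bound their total over all discs. If there are many intersections in
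a disc, then the auxiliary curve is very close to the osculating curve of the
same degree. Distinct rational auxiliary curves are far from each other, so
the distances to all of them can be glued into one function on $\C$, similar
to the contact functions of Ahlfors \cite{Ah}. The Laplacian of its logarithm
counts the intersections, and its mass is controlled by $\chi$.

All statements are proved in \S\,\ref{sc:pr}, and \S\,\ref{sc:rmk} lists some
questions which remain open.

\section{Proofs}\label{sc:pr}

Fix $u,v,T$ as in Theorem~\ref{th:main}. Put
\[
L=\log T>1,\qquad k=\lceil C_1L\rceil,\qquad N=\binom{k+2}2=O(L^2),
\]
where the absolute constant $C_1$ is chosen in Step 1 of
Proposition~\ref{pr:loc}. Constants implied by $O(\cdot)$ are absolute unless a
dependence is indicated. Let
\[
x=\frac{\log u}{2\pi i},\qquad y=\frac{\log v}{2\pi i},\qquad z=(x,y),\qquad
D=\frac d{dx},\qquad \rho=Dy .
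\]
The branches of $z$ on $\C\setminus S$ differ by vectors of $\ZZ^2$. The forms
$dx$ and $dy$ are nonzero sections of the line bundle $\Omega^1_\C(S)$ of
degree $\chi$. Let $Z$ be the zero divisor of the section $dx$.

\begin{lemma}\label{lm:ind}
We have $1\le\deg\rho\le\chi$, and $x,y$ are algebraically independent over
$\CC$.
\end{lemma}

\begin{proof}
The poles of $\rho$ are bounded by $Z$. If $\rho$ were constant, the residues
at a zero of $u$ would show that it is rational, and $u,v$ would be dependent.
Suppose that $z$ takes its values in an irreducible algebraic curve.
Continuation around a zero of $u$ shows that this curve is invariant under
translation by a vector $(a,b)$ with $a\ne0$. Then it is a line and $\rho$ is
constant, a contradiction.
\end{proof}

We now introduce the osculating curves. For $Q\in\CC[X,Y]$ and a multi-index
$\alpha=(\alpha_1,\alpha_2)$ define $Q_\alpha$ by
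$Q(z+w)=\sum Q_\alpha(z)w^\alpha$. If the coefficients of $Q$ are holomorphic
functions on an open subset of $\C\setminus S$ where $dx\neq0$, then
\begin{equation}\label{eq:d}
d\,Q_\alpha(z)=(DQ)_\alpha(z)\,dx+(\alpha_1+1)Q_{\alpha+(1,0)}(z)\,dx
+(\alpha_2+1)Q_{\alpha+(0,1)}(z)\,dy .
\end{equation}
For a fixed polynomial $Q$ put $e_j(Q)=D^j(Q(z))$. This is a linear form in
$Q$ which depends on the point of $\C$, and
\[
e_j(Q)=\sum_\alpha M_{j\alpha}Q_\alpha(z),\qquad
M_{j\alpha}(\xi)=D^j\bigl((z-z(\xi))^\alpha\bigr)(\xi).
\]
Here $M_{j\alpha}$ is a linear combination of products
$D^{j_1}y\cdots D^{j_r}y$ with $j_i\ge1$ and $\sum j_i\le j$. By induction the
poles of $D^jy$ are bounded by $(2j-1)Z$. So $M_{j\alpha}$ is a meromorphic
function on $\C$ with poles bounded by $2jZ$.

A {\em type} is a multi-index $\beta$ with $1\le|\beta|\le k$. There are fewer
than $N$ types. Given $\beta$, let
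\[
I=\{\alpha:\ |\alpha|\le|\beta|,\ \alpha\ne\beta\},\qquad n=\#I<N .
\]
Let $\mathcal V$ be the span of the monomials with exponents in $I$, and let
$\A=X^{\beta_1}Y^{\beta_2}+\mathcal V$. Both spaces are invariant under
translations of $\CC^2$, and translations act unipotently on $\mathcal V$.
Hence
\[
W_\beta:=\det(M_{j\alpha})_{0\le j<n,\ \alpha\in I}
=\det(D^jz^\alpha)_{0\le j<n,\ \alpha\in I}.
\]
This Wronskian is not identically zero by Lemma~\ref{lm:ind}, and
$\deg W_\beta\le n^2\chi$.

Let $\C_\beta$ be the set of points of $\C\setminus S$ where $dx\ne0$ and
$W_\beta\ne0$. For $\xi\in\C_\beta$ and a branch of $z$ there is a unique
polynomial $\Pi=\Pi(\xi)\in\A$ with
\begin{equation}\label{eq:osc}
e_j(\Pi)=0\qquad(0\le j<n).
\end{equation}
By Cramer's rule the $\Pi_\alpha(z)$ are single-valued meromorphic functions on
$\C$ of degree at most $n^2\chi$. Any meromorphic $f$ has
$\deg Df\le2\deg f+\chi$. So by \eqref{eq:d} the functions
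\[
s_\alpha=(D\Pi)_\alpha(z)\qquad(\alpha\in I)
\]
are also meromorphic on $\C$, of degree $O(n^2\chi)=O(k^4\chi)$. They do not
all vanish identically, for otherwise $\Pi$ would be a constant polynomial with
$\Pi(z)=0$.

We measure polynomials at a point $\xi\in\C\setminus S$ by
\[
\|Q\|_\xi^2=\sum_\alpha R^{2|\alpha|}|Q_\alpha(z)|^2,\qquad
R=\sqrt{T^2+(\im x)^2+(\im y)^2}.
\]
Note that $R$ is single-valued. For $P\in\A$ and a local branch of $z$ on
$\C_\beta$ put
\[
\Phi_P=\bigl(\|\Pi-P\|^2+R^2\|D\Pi\|^2\bigr)^{1/2}.
\]
We regard $\Delta f$ and $|\nabla f|^2$ as measures; as such they do not depend
on the local coordinate. Let
$\mu=(|\nabla\im x|^2+|\nabla\im y|^2)/R^2$. Differentiating, we find
\begin{equation}\label{eq:R}
|\nabla\log R|^2\le\mu,\qquad
\Delta\log R=\mu-2|\nabla\log R|^2\ge-\mu .
\end{equation}
The maps $x$ and $y$ to $\CC/\ZZ$ have degree at most $H$, and therefore
\begin{equation}\label{eq:area}
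\mu(\C\setminus S)\le2H\int_\RR\frac{dh}{T^2+h^2}\le2\pi\chi .
\end{equation}

\begin{lemma}\label{lm:mass}
Let $\C'$ be the complement of a finite set in $\C$. Let $f$ be a function on
$\C'$ which is locally the sum of a smooth and a subharmonic function, with
$\Delta f\ge-\nu$ for a finite positive measure $\nu$. Suppose that
$f\le(a_p+o(1))\log(1/|t|)$ at each deleted point $p$, where $t$ is a local
coordinate at $p$. Then the positive measure $\Delta f+\nu$ on $\C'$ has mass
at most $\nu(\C')+2\pi\sum a_p$.
\end{lemma}

\begin{proof}
Near $p$ let $h$ be the logarithmic potential of $\nu$, so that $\Delta h=\nu$
and $h$ is bounded above. For $\varepsilon>0$ the function
$f+h+(a_p+\varepsilon)\log|t|$ is subharmonic and bounded above in a punctured
disc, so it extends subharmonically to $p$. Thus $f$ is integrable on $\C$, and
its Laplacian on $\C$ is a measure whose atom at $p$ is at least
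$-2\pi(a_p+\varepsilon)$. This measure has total mass zero. Now let
$\varepsilon\to0$.
\end{proof}

The next proposition is the global part of the argument. Its point is that one
measure serves all rational polynomials at once.

\begin{proposition}\label{pr:glob}
Fix a type $\beta$ and $q_0\ge1$, and put $\tau=1/(20q_0^2)$. Let $\R$ be the
set of $P\in\A$ such that $qP\in\ZZ[X,Y]$ for some integer $1\le q\le q_0$.
There is a positive measure $\m_\beta$ on $\C_\beta$, of mass $O(k^6\chi)$,
such that for every $P\in\R$ and every local branch of $z$
\[
\Delta\log\Phi_P\le\m_\beta\quad\text{on the set }\{\Phi_P<\tau\}.
\]
\end{proposition}

\begin{proof}
Let $P\ne P'$ lie in $\R$. A nonzero coefficient of top degree of $P-P'$ has
modulus at least $q_0^{-2}$ and is not changed by translations. Since $R\ge1$,
\begin{equation}\label{eq:sep}
\|P-P'\|_\xi\ge20\tau\qquad\text{for all }\xi .
\end{equation}
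Put $\Phi=\inf_{P\in\R}\Phi_P$. Changing the branch of $z$ by $a\in\ZZ^2$
replaces $\Phi_P$ by $\Phi_{P(\cdot+a)}$. As $\R$ is invariant under integer
translations, $\Phi$ is single-valued on $\C_\beta$.

Given $\xi$, take a neighbourhood in which the norms $\|\cdot\|_{\xi'}$ are
within a factor $2$ of $\|\cdot\|_\xi$ and $\|\Pi(\xi')-\Pi(\xi)\|_\xi\le\tau$.
If $\Phi_P<3\tau$ somewhere in it, then $\|\Pi(\xi)-P\|_\xi<7\tau$. By
\eqref{eq:sep} this happens for at most one $P\in\R$. So the set
$O=\{\Phi<3\tau\}$ is open, and on it $\Phi$ locally coincides with a single
$\Phi_P$.

Write $\delta_\alpha=(\Pi-P)_\alpha(z)$. Then $\Phi_P$ is the Euclidean norm of
the vector with entries
\[
G_\alpha=R^{|\alpha|}|\delta_\alpha|,\qquad
G'_\alpha=R^{|\alpha|+1}|s_\alpha|\qquad(\alpha\in I).
\]
Choose locally a smooth $h$ with $\Delta h=(k+1)\mu$. By \eqref{eq:R}, each
entry multiplied by $e^h$ has a subharmonic logarithm or vanishes identically.
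Hence $\log(e^h\Phi_P)$ is subharmonic, that is,
\begin{equation}\label{eq:lower}
\Delta\log\Phi_P\ge-(k+1)\mu .
\end{equation}

We claim that
\begin{equation}\label{eq:energy}
\int_O|\nabla\Phi|^2=O(\tau^2k^6\chi).
\end{equation}
Almost everywhere on $O$ we have
$|\nabla\Phi|^2\le\sum|\nabla G_\alpha|^2+\sum|\nabla G'_\alpha|^2$. By
\eqref{eq:d},
\[
d\delta_\alpha=s_\alpha\,dx+(\alpha_1+1)\delta_{\alpha+(1,0)}\,dx
+(\alpha_2+1)\delta_{\alpha+(0,1)}\,dy .
\]
Both $|\nabla\im x|^2$ and $|\nabla\im y|^2$ are at most $R^2\mu$. Together
with \eqref{eq:R} this gives $\sum|\nabla G_\alpha|^2\le Ck^2\Phi^2\mu$. By
\eqref{eq:area} these terms contribute $O(\tau^2k^2\chi)$.

Next let $G=G'_\alpha$ with $s_\alpha\not\equiv0$. This function is globally
defined and does not depend on $P$. Put $\theta=3\tau$ and
$f=\log(\theta^2+G^2)$. Away from $S$ and from the zeros and poles of
$s_\alpha$,
\[
\Delta f=\frac{2G^2}{\theta^2+G^2}\,\Delta\log G
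+\frac{4\theta^2|\nabla G|^2}{(\theta^2+G^2)^2}
\ge-2(k+1)\mu+\frac{4\theta^2|\nabla G|^2}{(\theta^2+G^2)^2}.
\]
At the points of $S$ we have $R=O(\log(1/|t|))$, with a constant depending on
the point. So Lemma~\ref{lm:mass} applies with $\nu=2(k+1)\mu$ and with $a_p$
equal to twice the order of the pole of $s_\alpha$ at $p$. It gives
\[
\int_{\{G\le\theta\}}|\nabla G|^2\le
4\pi\theta^2\bigl((k+1)\chi+\deg s_\alpha\bigr)=O(\tau^2k^4\chi).
\]
Since $G\le\theta$ on $O$ and $\#I=O(k^2)$, this proves \eqref{eq:energy}.

Fix a smooth concave nondecreasing function $\gamma$ with $\gamma(t)=t-\frac12$
for $t\le0$ and $\gamma(t)=0$ for $t\ge1$. Put
$\Psi=\gamma(\log(\Phi/\tau))\le0$. Locally on $\C_\beta$, the function $\Psi$
is either zero or equal to $\gamma(\log(\Phi_P/\tau))$ for a single $P$. By
\eqref{eq:lower} and the chain rule, $\Delta\Psi\ge-\nu$ with
\[
\nu=(k+1)\mu+C\tau^{-2}\mathbf 1_O|\nabla\Phi|^2 .
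\]
The mass of $\nu$ is $O(k^6\chi)$ by \eqref{eq:area} and \eqref{eq:energy}.
By Lemma~\ref{lm:mass} with all $a_p=0$, the same holds for
$\m_\beta=\Delta\Psi+\nu$. Finally, where $\Phi_P<\tau$ the functions $\Psi$
and $\log\Phi_P$ differ by a constant, so
$\Delta\log\Phi_P=\Delta\Psi\le\m_\beta$.
\end{proof}

To convert this mass into a number of zeros we use the following lemma.

\begin{lemma}\label{lm:zeros}
Let $F\not\equiv0$ be holomorphic near the closure of the unit disc
$\mathbb D$, and let $n\ge1$. Let $\phi$ be a locally integrable function on
$\mathbb D$ with
\[
\bigl|\phi-\log\max_{0\le j\le n}|F^{(j)}|\bigr|\le K\quad\text{a.e.},\qquad
\Delta\phi\le\m,
\]
where $\m$ is a positive measure. Then $F$ has $O(\m(\mathbb D)+K+n^2)$ zeros
in $|t|\le1/2$.
\end{lemma}

\begin{proof}
Let $\n(a)$ be the number of zeros in $|t|\le a$, with multiplicities. Take
$1/2\le a<b<1$ and put $h=b-a$, $m=\n(b)$. Write $F=pG$, where
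$p=\prod_{i=1}^m(t-t_i)$ and $G$ has no zeros in $|t|\le b$. With
$\sigma=1+\sum|t-t_i|^{-1}$ we have $|p^{(j)}/p|\le\sigma^j$ and
$|p\,(1/p)^{(j)}|\le j!\,\sigma^j$. By the Leibniz rule,
$\max_{j\le n}|F^{(j)}/F|$ and $\max_{j\le n}|G^{(j)}/G|$ differ by a factor of
at most $(2n\sigma)^n$. The logarithm $\psi$ of the second maximum is
subharmonic in $|t|<b$, and
\[
\bigl|\phi-\log|F|-\psi\bigr|\le K+n\log(2n\sigma).
\]
The mean of $|t-t_i|^{-1}$ over $\mathbb D$ is at most $2$. By concavity, the
mean of $\log\sigma$ is at most $\log(1+2m)\le2\sqrt m$.

Take a smooth function $0\le\eta\le1$, supported in $|t|<b$ and equal to $1$ on
$|t|\le a$, whose Laplacian is $O(h^{-2})$. Integrating by parts,
\[
2\pi\n(a)\le\int\eta\,\Delta(\log|F|+\psi)\le
\m(\mathbb D)+Ch^{-2}\bigl(K+n\log2n+n\sqrt m\bigr).
\]
Since $Ch^{-2}n\sqrt m\le m/32+O(n^2h^{-4})$, we obtain
\[
\n(a)\le\tfrac1{32}\n(b)+O\bigl(h^{-4}(\m(\mathbb D)+K+n^2)\bigr).
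\]
Iterate this along the radii $1-2^{-i}$, $i\ge1$. The resulting series
converges because $2^4<32$, and the remainder tends to zero because $\n(1)$ is
finite.
\end{proof}

Let $E$ be the set of points counted in Theorem~\ref{th:main} at which
$|\rho|\le1$. At a point of $E$ we have $z\in\frac1m\ZZ^2$ for some integer
$1\le m\le T$. In particular $E$ lies on the curve
$\Lambda=\{|u|=1\}\subset\C$.

We define a finite exceptional set $\Sigma$. It contains $S$, the zeros of
$dx$, the set $\rho^{-1}\{0,1\}$ and the zeros of all $W_\beta$. The components
of $\Lambda$ which miss these points are disjoint smooth circles, and we add to
$\Sigma$ one point from each. If there are $m$ such circles, they cut $\C$ into
at least $m-g+1$ pieces. Each piece meets $S$, by the maximum principle for
$\log|u|$, so $m\le\chi+1$. Since also $\#S\le3\chi$,
\[
\#\Sigma=O(N^3\chi)=O(L^6\chi).
\]
We apply Proposition~\ref{pr:glob} with $q_0=\exp(C_2L^4)$, where $C_2$ is
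chosen in Step 1 below, and put $\m=\sum_\beta\m_\beta$. Then
$\m(\C)=O(L^8\chi)$.

\begin{proposition}\label{pr:loc}
Let $\xi_0\in E$ and $T^{-2}\le r\le T$. Let $B\subset\C\setminus\Sigma$ be a
domain containing $\xi_0$ which a branch of $x$ maps biholomorphically onto the
disc $|x-x(\xi_0)|<r$. Denote by $B_a$ the part of $B$ where
$|x-x(\xi_0)|<ar$. Then
\[
\#(E\cap B_{1/32})\le CL\bigl(L^8+\m(B)\bigr).
\]
\end{proposition}

\begin{proof}
Choose the branch with $z(\xi_0)=(x_0,y_0)\in[0,1)^2$, and use $x$ as a
coordinate on $B$. The function $\rho$ omits $0,1,\infty$ on $B$, and
$|\rho(\xi_0)|\le1$. By Schottky's theorem $|\rho|\le C$ on $B_{1/2}$. Hence
$|x|,|y|,R\le CT$ there.

\smallskip\noindent
{\em Step 1: the auxiliary curve.} Take $N$ points of $E\cap B_{1/32}$, with
coordinates $x_j$ and denominators $m_j\le T$, and consider
\[
\Theta(t)=\det\Bigl(m_j^k\,z\bigl(x_0+t(x_j-x_0)\bigr)^\alpha\Bigr)_{j\le N,\
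|\alpha|\le k}.
\]
For $|t|\le3$ this function is holomorphic and bounded by $N!\,(CT^2)^{kN}$.
Expand the columns in Taylor series. Only terms with pairwise distinct
exponents survive, so $\Theta$ vanishes at $t=0$ to order at least $\binom N2$.
The Schwarz lemma gives
\[
|\Theta(1)|\le3^{-\binom N2}N!\,(CT^2)^{kN}<1
\]
if $C_1$ is large enough. Since $\Theta(1)$ is an integer, it is zero.

Thus the integer matrix with rows $(m_j^kz(x_j)^\alpha)_{|\alpha|\le k}$,
indexed by all points of $E\cap B_{1/32}$, has rank less than $N$. By Cramer's
rule these points satisfy $P_0(z)=0$ for a nonzero $P_0\in\ZZ[X,Y]$ of degree
at most $k$, with coefficients at most $N!\,(CT^2)^{kN}=e^{O(L^4)}$. By
Gelfond's inequality \cite[Lemma 1.6.11]{BG}, the coefficients of a divisor of
$P_0$ in $\ZZ[X,Y]$ are at most $4^k$ times this bound. We choose $C_2$ so that
they are at most $q_0$.

Let $P$ be one of the at most $k$ nonconstant irreducible factors of $P_0$, and
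let $\ell$ be the number of our points at which $P(z)=0$. It suffices to prove
that $\ell=O(L^8+\m(B))$. So we may assume that $\ell\ge C_3L^8$ with $C_3$
large. The constants implied in Steps 2--4 do not depend on $C_3$.

\smallskip\noindent
{\em Step 2: smallness.} The polynomial $P$ is absolutely irreducible.
Otherwise its rational zeros would lie on two distinct conjugate components,
and there would be at most $k^2$ of them. Choose $\beta$ with $|\beta|=\deg P$
such that the corresponding coefficient $q$ of $P$ is not zero. Then
$P/q\in\R$ for this type.

Put $F=P(z)$ and $\varepsilon=(3/5)^\ell$. We have $F\not\equiv0$ by
Lemma~\ref{lm:ind}, and $|F|\le e^{O(L^4)}$ on $B_{1/2}$. Divide $F$ by
$\prod(x-x_j)$, taken over the $\ell$ zeros. Each factor is at most $9r/32$ on
$B_{1/4}$ and at least $15r/32$ on $\partial B_{1/2}$. By the maximum principle
$|F|\le e^{O(L^4)}\varepsilon$ on $B_{1/4}$. As $r\ge T^{-2}$ and $n=O(L^2)$,
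Cauchy's estimates give, for $j\le n$ and $|\alpha|\le k$,
\begin{equation}\label{eq:small}
|D^jF|\le e^{O(L^4)}\varepsilon\ \text{ on }B_{1/8},\qquad
|M_{j\alpha}|\le e^{O(L^3)}\ \text{ on }B_{1/4}.
\end{equation}
In particular $|W_\beta|\le e^{O(L^5)}$ on $B_{1/4}$.

\smallskip\noindent
{\em Step 3: a lower bound for $W_\beta$.} Let $w_\alpha$ be the monomial
$X^{\alpha_1}Y^{\alpha_2}$. Put $\partial=P_Y\partial_X-P_X\partial_Y$ and
\[
J=\det(\partial^jw_\alpha)_{0\le j<n,\ \alpha\in I}\in\ZZ[X,Y],\qquad
\deg J\le n^2k=O(L^5).
\]
The operator $\partial$ induces a nonzero derivation of the function field of
the curve $P=0$, and its field of constants is $\CC$. The $w_\alpha$,
$\alpha\in I$, are linearly independent on this curve, because $\mathcal V$
contains no nonzero multiple of $P$. Hence $P$ does not divide $J$. By
B\'ezout's theorem they have $O(L^6)$ common zeros. So $J(z)\ne0$ at one of our
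$\ell$ points, say $\xi_1$. As $z(\xi_1)$ has a denominator at most $T$,
\begin{equation}\label{eq:J}
|J(z(\xi_1))|\ge T^{-\deg J}\ge e^{-O(L^6)}.
\end{equation}

Let $\D=P_Y(z)D$. For any polynomial $G$ we have
$\D(G(z))=(\partial G)(z)+G_Y(z)\,DF$. Therefore
\[
\D^jz^\alpha-(\partial^jw_\alpha)(z)=
\sum_{i<j}\D^{\,j-1-i}\bigl((\partial^iw_\alpha)_Y(z)\,DF\bigr).
\]
For $i<n$ the polynomial $\partial^iw_\alpha$ has degree at most $nk$, and each
application of $\partial$ multiplies the sum of the moduli of the coefficients
by at most $e^{O(L^4)}$. So $\partial^iw_\alpha$ and $(\partial^iw_\alpha)_Y$,
evaluated at $z$, are at most $e^{O(L^6)}$ on $B_{1/2}$. Each application of
$\D$ multiplies a supremum by at most $e^{O(L^4)}$, if we shrink the disc by
$r/(32n)$. By \eqref{eq:small}, the right-hand side above is at most
$e^{O(L^6)}\varepsilon$ at $\xi_1$. Taking determinants,
\[
\bigl|P_Y(z)^{\binom n2}W_\beta-J(z)\bigr|
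=\bigl|\det(\D^jz^\alpha)-J(z)\bigr|\le e^{O(L^8)}\varepsilon
\quad\text{at }\xi_1 .
\]
For large $C_3$ this is less than half of the lower bound \eqref{eq:J}. Since
$|P_Y(z)|\le e^{O(L^4)}$, we get $|W_\beta(\xi_1)|\ge e^{-O(L^8)}$. Now
$W_\beta$ has no zeros in $B$ and is at most $e^{O(L^5)}$ on $B_{1/4}$.
Harnack's inequality gives
\begin{equation}\label{eq:W}
|W_\beta|\ge e^{-O(L^8)}\quad\text{on }B_{1/8}.
\end{equation}

\smallskip\noindent
{\em Step 4: comparison with $\Phi_{P/q}$.} Put $\delta=\Pi-P/q$. Both $\delta$
and $D\Pi$ take values in $\mathcal V$. Differentiating \eqref{eq:osc} gives
$e_j(D\Pi)=-e_{j+1}(\Pi)$ for $j<n$. Hence
\begin{gather*}
e_j(\delta)=-D^jF/q\quad(j<n),\qquad e_j(D\Pi)=0\quad(j<n-1),\\
e_{n-1}(D\Pi)=-e_n(\delta)-D^nF/q .
\end{gather*}
By \eqref{eq:small} and \eqref{eq:W}, the matrix
$(M_{j\alpha})_{j<n,\,\alpha\in I}$ and its inverse have entries at most
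$e^{O(L^8)}$ on $B_{1/8}$. So the vectors
$(\delta_\alpha(z),s_\alpha)_{\alpha\in I}$ and $(F,DF,\dots,D^nF)$ are linear
functions of each other, with coefficients at most $e^{O(L^8)}$. Since
$1\le R\le CT$,
\begin{equation}\label{eq:comp}
\log\Phi_{P/q}=\log\max_{j\le n}|D^jF|+O(L^8)\quad\text{on }B_{1/8}.
\end{equation}
In particular $\Phi_{P/q}\le e^{O(L^8)}\varepsilon<\tau$ on $B_{1/8}$ if $C_3$
is large. By Proposition~\ref{pr:glob}, $\Delta\log\Phi_{P/q}\le\m$ there.

Rescale $B_{1/8}$ to the unit disc. This changes the logarithm on the right of
\eqref{eq:comp} by $O(L^3)$. Lemma~\ref{lm:zeros} with $K=O(L^8)$ now gives
$\ell=O(\m(B)+L^8)$.
\end{proof}

It remains to cover $E$ by few discs with small overlaps.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Exchanging $u$ and $v$ replaces $\rho$ by $1/\rho$, so it is enough to bound
$\#E$. We measure lengths by $|dx|$. The curve $\Lambda$ has length
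$\deg u\le T\chi$, and $\Lambda\setminus\Sigma$ is a finite union of open arcs,
along each of which $x$ is real and monotone. Let $\zeta$ be the sum of the
local degrees $e_p$ of $u$ at the points $p\in\Sigma$ with $u(p)\ne0,\infty$.
Since $dx$ vanishes at $p$ to order $e_p-1$, we have
$\zeta\le\#\Sigma+\chi=O(L^6\chi)$.

For $\xi\in\Lambda\setminus\Sigma$ let $r(\xi)$ be the largest $r\le T$ such
that the local inverse of $x$ at $\xi$ extends to the disc of radius $r$ about
$x(\xi)$, with values in $\C\setminus\Sigma$. Put $r=0$ on $\Lambda\cap\Sigma$.
The function $r$ is $1$-Lipschitz along the arcs. For $0<a\le r(\xi)$ let
$B(\xi,a)$ be the image of the disc of radius $a$. Each point of $B(\xi,a)$ is
joined to the horizontal diameter by a vertical segment. By uniqueness of
lifts, the foot of this segment on $\Lambda$ is determined by the point alone.
The diameter lies in an arc and is embedded. Hence $B(\xi,a)$ is embedded as
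well. Moreover, if a point lies in $B(\xi,a)$, then $\xi$ is on the same arc as
its foot, at distance less than $a$ from the foot.

The map $x:\C\setminus u^{-1}\{0,\infty\}\to\CC/\ZZ$ is a finite branched
covering. So if $0<r(\xi)<T$, some radius of $B(\xi,r(\xi))$ ends at a point
$p\in\Sigma$. Conversely, fix $p$ and a value of $x(p)$. A straight segment
issuing from $x(p)$ has at most $e_p$ lifts which start at $p$ and then avoid
$\Sigma$. The real points within distance $a$ of $x(p)$ form an interval of
length at most $2a$. Consequently, for $0<a<T$,
\begin{equation}\label{eq:len}
\text{the set }\{\xi\in\Lambda:\ r(\xi)\le a\}\text{ has length at most }
2a\zeta .
\end{equation}
An interval of length $2T^{-2}$ contains at most three rational numbers with
denominator at most $T$. So the same argument shows that at most $3\zeta$
points of $E$ have $r\le T^{-2}$.

The other points lie in the $O(L)$ sets
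\[
E_a=\{\xi\in E:\ a\le r(\xi)<2a\},\qquad a=2^jT^{-2}\le T,\quad j\ge0 .
\]
Choose a maximal subset $E'_a\subset E_a$ in which points on the same arc are
at distance at least $a/32$. The discs $B(\xi,a/32)$, $\xi\in E'_a$, cover
$E_a$. The open subarcs of length $a/32$ centred at the points of $E'_a$ are
disjoint, and $r\le3a$ on them. If $3a<T$, then $\#E'_a\le192\zeta$ by
\eqref{eq:len}. Otherwise $\#E'_a\le32T\chi/a\le96\chi$. By the remark on feet,
no point of $\C$ lies in more than $65$ of the discs $B(\xi,a)$,
$\xi\in E'_a$. Applying Proposition~\ref{pr:loc} to these discs, we get
\[
\#E_a\le CL\bigl(L^8\,\#E'_a+65\,\m(\C)\bigr)=O(L^{15}\chi).
\]
Summing over $a$ gives $\#E=O(L^{16}\chi)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:gcd}]
Theorem~\ref{th:main} with $T=3+H/\chi$ bounds the number of common zeros. At a
zero of $u-1$ of order $m$ the form $dx$ vanishes to order $m-1$, so
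multiplicities add at most $\chi$. The second assertion follows for
$H\ge\chi$. For $H<\chi$ it follows from the trivial bound $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:abc}]
The reduction to a gcd follows the idea of \cite{CZ1}. First we remove
multiplicities, as in \cite{BM}. Write $A(u,v)$ as a combination, with nonzero
coefficients, of $m=O_A(1)$ linearly independent monomials in $u,v$. Their
Wronskian, divided by their product, is a nonzero holomorphic section of
$\Omega^1_\C(S)^{\otimes\binom m2}$. At $\xi\notin S$ it vanishes to order at
least $\ord_\xi A(u,v)-m+1$. So it suffices to bound the number of multiple
zeros $\xi$.

At most $\chi$ of them are zeros of $dx$. Those which map to a singular point
$(u_0,v_0)$ of the curve $A=0$ in $\Gm^2$ are bounded by
Corollary~\ref{co:gcd} for $u/u_0$ and $v/v_0$. Any other $\xi$ maps to a
smooth point of a component of $A=0$, with the same tangent direction. Let
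$\Gamma$ be the smooth projective model of this component, and let
$\lambda=d\log V/d\log U:\Gamma\to\mathbb P^1$. Then
$\rho(\xi)=\lambda(u(\xi),v(\xi))$. If $\lambda$ is constant, there are at most
$\chi$ such points.

Suppose that $\lambda$ is not constant. Let $\C'$ be one of the $O_A(1)$
components of the normalized fibre product of $\rho$ and $\lambda$. It has
degree $O_A(1)$ over $\C$ and degree at most $\chi$ over $\Gamma$. Over $\C$ it
ramifies only above the $O_A(\chi)$ points where $\rho$ equals a critical value
of $\lambda$. Let $S'\subset\C'$ consist of the preimages of $S$ and of the
zeros and poles of $U,V$. By the Riemann--Hurwitz formula the corresponding
$\chi'$ satisfies $\chi\le\chi'=O_A(\chi)$. The $S'$-units $u'=u/U$ and
$v'=v/V$ have degree $O_A(H+\chi)$. Each $\xi$ under consideration lifts to a
point of some $\C'\setminus S'$ at which $u'=v'=1$.

If $u',v'$ are independent, Corollary~\ref{co:gcd} gives the required bound.
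Suppose that $u'^av'^b$ is constant, with $(a,b)\ne0$. On $\C'$ we have
$d\log v'=\rho\,d\log u'$, so $(a+b\rho)\,d\log u'=0$. As $\rho$ is not
constant, $u'$ and $v'$ are constant. They are not both equal to $1$, since
$A(u,v)\not\equiv0$. Such a component therefore contributes no points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:tors}]
We use Galois conjugates as in \cite{CZ1,CZ2}. Let $\C$ be the smooth
projective model of $\Gamma$, and let $S$ be the set of points which do not map
to $\Gm^n$. Then $\chi\le2g+(n+1)d$. Since $\Gamma$ is not a translate of a
subtorus, two of the coordinates, say $u$ and $v$, are independent, and they
have degree at most $d$.

A torsion point of order $m$ on $\Gamma$ has at least $\varphi(m)/\kappa$
conjugates on $\Gamma$. At each of them $(u,v)$ has order at most $m$.
Theorem~\ref{th:main} with $T=\max(3,d,m)$ and the bound
$\varphi(m)\gg m/\log2m$ give $m=O_n(\kappa(d+g)\log^{17}T)$. As $g\le d^2$,
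this forces $\log T=O_n(\log3\kappa d)$, and the bound for the order follows.
Applying Theorem~\ref{th:main} once more, with $T=(3\kappa d)^{O_n(1)}$, bounds
the number of all torsion points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:ex}]
(i) On $\mathbb P^1$ take $u=(1+t^a)^b$ and $v=(1+2t^a)^b$. Then $\chi=2a-1$
and $H=ab$, and both $u-1$ and $v-1$ vanish to order $a$ at $t=0$.

(ii) For $a\ge2$ and $b\ge1$ consider the curve
\[
V^b+(1+U+\dots+U^{a-1})(1+V+\dots+V^{b-1})=0 .
\]
It is absolutely irreducible by Eisenstein's criterion. It is not a translate
of a subtorus, since the equation has at least three terms. Its degree is
$a+b-2$, and its genus is at most $(a-2)(b-1)$. At $(\omega,\omega^a)$ the
left-hand side equals $1+\omega+\dots+\omega^{ab}$. This vanishes for every
$\omega\ne1$ with $\omega^m=1$, where $m=ab+1$. Now take
$b=\lfloor d/2\rfloor$ and $a=2+\lfloor g/(2d)\rfloor$.
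\end{proof}

\section{Remarks and problems}\label{sc:rmk}

\noindent
I. We have not tried to optimize the exponent $16$. Our argument does not
decide whether any logarithmic factor is needed, so the endpoint $\theta=0$ of
Problem~\ref{pb:1} is not settled here.

\begin{problem}
Do all independent $S$-units satisfy $\deg\gcd(u-1,v-1)\le C\chi$?
\end{problem}

\noindent
II. The periods of $x$ and $y$ are integers. This makes the determinants in
Proposition~\ref{pr:loc} rational, and it makes the set $\R$ in
Proposition~\ref{pr:glob} both separated and invariant under monodromy. The
period lattice of a general abelian variety has no such arithmetic structure,
so the proof does not carry over. A positive answer to the following question
would improve both multiplicity bounds of \cite{DZ}.

\begin{problem}
Is there an absolute constant $c$ such that every point of a curve of degree
$H$ and geometric genus $g\ge2$ in a polarized abelian variety has multiplicity
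$O(g\log^c(3+H/g))$?
\end{problem}

\end{document}
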